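\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\inte}{{\rm int}\,}

\begin{document}

\title{Simply connected $3$--manifolds that cannot be leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit an arc in $\R^3$ whose complement is simply connected and is not homeomorphic to any leaf of a codimension one $C^2$ foliation of a closed manifold. The obstruction is a number, modelled on an invariant of attractors, that measures the complexity of an isolated end. It is finite for every isolated end of a simply connected leaf with more than one end. We then determine which simply connected $3$--manifolds with $k$ ends, $2\le k<\infty$, are leaves: they are exactly the connected sums of $k$ contractible basins of attraction.
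\end{abstract}

\maketitle

\section{Introduction}

A noncompact leaf of a foliation of a closed manifold has to accumulate somewhere, and one expects this to impose some repetition on its topology. Making this precise is the \emph{realization problem}, which goes back to Sondow \cite{So}:
\smallskip

``decide which open manifolds are homeomorphic to a leaf of a codimension one foliation of a closed manifold''.
\smallskip

Unless otherwise stated, foliations in this paper have codimension one and class $C^2$, and are defined on closed manifolds. We say that a manifold \emph{is a leaf} if it is homeomorphic to a leaf of such a foliation.

Every open surface is a leaf \cite{CC87}. The first manifolds that are not were found by Ghys \cite{Gh} and by Inaba, Nishimori, Takamura and Tsuchiya \cite{INTT}. They are infinite connected sums of $3$--manifolds, the obstruction comes from torsion in the fundamental group, and it applies even to $C^0$ foliations. Simply connected examples were obtained later: by Attie and Hurder \cite{AH} in dimension six, by Souza and Schweitzer \cite{SS} in dimensions five and higher, and by Meni\~no Cot\'on and Schweitzer \cite{MS1,MS2} in dimension four. These rely on large and irregular homology or homotopy groups, or on exotic smooth structures. To our knowledge the remaining case, that of simply connected $3$--manifolds, has stayed open. Neither mechanism is available for such a manifold when it has finitely many ends, since it has a unique smooth structure and the homotopy type of a finite wedge of spheres.
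\smallskip

A third mechanism appears in a problem about attractors. S\'anchez-Gabites \cite{SG} observed that the iterates of a neighbourhood of an attractor $K\subseteq\R^3$ form a neighbourhood basis of mutually homeomorphic sets. Hence a certain number $r(K)$, which records how complicated small neighbourhoods of $K$ must be, is finite. He also showed that $r$ is infinite for some wild arcs. We carry this idea over to foliations, with an end of a leaf in place of the attractor and holonomy in place of the iterated map. The results are the following.
\begin{itemize}
\item There is an arc in $\R^3$ whose complement is simply connected and is not a leaf (Theorem \ref{teo:arc}).
\item A simply connected $3$--manifold with $k$ ends, $2\le k<\infty$, is a leaf if and only if it is a connected sum of $k$ contractible manifolds, each of which is the basin of attraction of an attractor (Theorem \ref{teo:char}). Only countably many are leaves, and uncountably many are not.
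\item For every $n\ge3$ there is an $n$--manifold with the homotopy type of $\Sp^{n-1}$ that is not a leaf (Theorems \ref{teo:arc} and \ref{teo:high}).
\end{itemize}
Our arguments use the $C^2$ hypothesis, and they do not decide the case of contractible manifolds. See Section \ref{sec:final}.
\smallskip

Holonomy readily produces copies of a hypersurface far out in an end. The difficulty is that a copy might bound a compact region instead of cutting off the end. We exclude this in Section \ref{sec:pers} with a variant of Novikov's vanishing cycle argument \cite{No}. Higher dimensional forms of that argument are due to Schweitzer \cite{Sc}, and Meni\~no Cot\'on and Schweitzer have applied them, as well as $C^2$ theory, to the realization problem \cite{MS1,MS2}. Section \ref{sec:per} deals with ends that do not accumulate on their own leaf. For proper leaves, results of this kind go back to Nishimori \cite{Ni} and Cantwell and Conlon \cite{CC81}. We need to allow nonproper leaves, so we include a proof.

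\subsection*{Requirements} We assume the basic theory of foliations, including holonomy and Reeb's local stability theorem \cite{CaCo}. Three deeper results are stated in Section \ref{sec:per}. From $3$--manifold topology we use Dehn's lemma, the sphere theorem, the existence and uniqueness of smooth structures, the Poincar\'e conjecture, and two theorems of McMillan stated in Section \ref{sec:char}. All leaves considered have dimension $n\ge 3$.

\section{A simply connected manifold that cannot be a leaf}\label{sec:arc}

We begin with the example, taking for granted the properties proved later. For a compact set $K\subseteq\R^3$, the number $r(K)$ is the least $r$ such that $K$ has arbitrarily small compact manifold neighbourhoods $N$ with ${\rm rk}\,H_1(N;\mathbb{Z}_2)\le r$. If there is no such $r$, then $r(K)=\infty$ \cite[Section 3]{SG}. In the next section we attach a similar number $\rho(e)$ to an isolated end $e$ of a simply connected manifold. It depends only on the topology of the manifold, and it has:
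\begin{itemize}
\item the \emph{comparison property}: if $K\subseteq\R^3$ is an arc with simply connected complement and $e$ is the end of $\R^3-K$ at $K$, then $2r(K)\le\rho(e)$;
\item the \emph{finiteness property}: if $e$ is an isolated end of a simply connected leaf with at least two ends, then $\rho(e)<\infty$.
\end{itemize}

Fox and Artin \cite[Example 1.3]{FA} constructed an arc that is not cellular although its complement in $\Sp^3$ is simply connected. The arc $A^*$ of \cite[Section 2]{SG} consists of a row of shrinking copies $F_1,F_2,\ldots$ of it, together with their limit point $p_\infty$. Consecutive copies $F_i$ and $F_{i+1}$ lie on opposite sides of a plane that meets $A^*$ only at their common endpoint. It is proved there that $r(A^*)\ge r(F_1)+\dots+r(F_s)\ge s$ for every $s$, so that $r(A^*)=\infty$.

\begin{theorem}\label{teo:arc}
The open set $\R^3-A^*$ is simply connected, has the homotopy type of $\Sp^2$, and is not a leaf.
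\end{theorem}

\begin{proof}
Let $\Sp^3$ be the union of two balls $B$ and $B'$ with common boundary $S$. Suppose $Y\subseteq B$ and $Y'\subseteq B'$ are compact, have connected complements, and both meet $S$ in the same single point. Since $S$ minus a point is a plane, van Kampen's theorem gives
\[\pi_1(\Sp^3-(Y\cup Y'))=\pi_1(B-Y)*\pi_1(B'-Y')=\pi_1(\Sp^3-Y)*\pi_1(\Sp^3-Y').\]
(Wedges of Cantor sets are treated in a similar way in \cite{GR}.)

Let $C_s$ be the convex hull of $F_{s+1}\cup F_{s+2}\cup\dots\cup\{p_\infty\}$. By induction, the complement of $F_1\cup\dots\cup F_s\cup C_s$ is simply connected. Any loop in $\Sp^3-A^*$ misses $C_s$ for large $s$, so $\Sp^3-A^*$ is simply connected. By Alexander duality it is contractible. Removing the point at infinity leaves a simply connected manifold with two ends and the homotopy type of $\Sp^2$.

If $e$ is its end at $A^*$, then $\rho(e)\ge 2r(A^*)=\infty$ by comparison. By the finiteness property, the manifold is not a leaf.
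\end{proof}

\section{The definition of $\rho(e)$}\label{sec:def}

Let $L$ be a simply connected open manifold. Every closed connected hypersurface in $L$ (always taken to be bicollared) separates it into two \emph{sides}. If $e$ is an isolated end of $L$, a \emph{nice neighbourhood} of $e$ is a closed side $E$ of such a hypersurface which is a neighbourhood of $e$ and has no other end.

When $L$ is smooth there are arbitrarily small nice neighbourhoods. Indeed, remove the interior of a large compact connected submanifold and take the component that leads to $e$. Its boundary is connected because $H_1(L)=0$. In the same way, if $L$ has at least two ends then it contains a closed connected hypersurface with two noncompact sides. We call such a hypersurface \emph{essential}.

We shall often use the following remark: \emph{a closed noncompact subset of a nice neighbourhood of $e$ whose frontier is compact is again a neighbourhood of $e$.}

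\begin{definition}
$\rho(e)$ is the least integer $m$ such that $e$ has arbitrarily small nice neighbourhoods $E$ for which $\pi_1(\partial E)$ can be generated by $m$ elements. If there is no such integer, $\rho(e)=\infty$.
\end{definition}

The comparison property is immediate. If $E$ is a small nice neighbourhood of the end of $\R^3-K$ at $K$, then $E\cup K$ is a small manifold neighbourhood of $K$ with connected boundary, say of genus $\gamma$. Alexander duality and the Mayer--Vietoris sequence give ${\rm rk}\,H_1(E\cup K;\mathbb{Z}_2)=\gamma$, while $\pi_1(\partial E)$ needs $2\gamma$ generators.

Let $g:O\to O$ be continuous and injective. A compact set $K=g(K)$ is an \emph{attractor} if it has an open neighbourhood whose compact subsets are eventually carried into any given neighbourhood of $K$ by the iterates of $g$. The largest such open set is its \emph{basin}. We give $L\cup\{e\}$ the topology of the end compactification.

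\begin{definition}
An isolated end $e$ is \emph{periodic} if $\{e\}$ is an attractor for some continuous injective map $g:O\to O$, where $O$ is an open neighbourhood of $e$ in $L\cup\{e\}$.
\end{definition}

The next lemma is the observation of \cite[Section 4]{SG}, phrased for ends.

\begin{lemma}\label{lem:per}
If $L$ is smooth and $e$ is periodic, then $\rho(e)<\infty$.
\end{lemma}

\begin{proof}
Choose a nice neighbourhood $E$ in the basin. Since $E\cup\{e\}$ is compact, $g^k(E)$ is closed in $L$. It is noncompact, and by invariance of domain its frontier is the bicollared hypersurface $g^k(\partial E)$. So for large $k$ the sets $g^k(E)$ are arbitrarily small nice neighbourhoods of $e$, and their boundaries are all homeomorphic.
\end{proof}

\textbf{Standing notation.} In Sections \ref{sec:pers} to \ref{sec:fin}, $L$ is a simply connected noncompact leaf of a foliation $\mathcal{F}$ of a closed connected manifold $M$. Since $L$ lifts diffeomorphically to any finite cover of $M$, we may assume that $M$ is oriented and $\mathcal{F}$ is transversely oriented. We fix a smooth flow $\varphi_s$ transverse to $\mathcal{F}$. A \emph{flow box} is a $C^2$ chart whose horizontal slices are plaques and whose vertical lines are orbit segments.

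The \emph{limit set} $\lim(e)$ of an end of a leaf is the intersection of the closures in $M$ of its neighbourhoods. It is nonempty, compact and saturated (that is, a union of leaves). We call the end \emph{recurrent} if its limit set contains the leaf to which it belongs.

\section{The persistence property}\label{sec:pers}

Let $\Sigma\subseteq L$ be a smooth closed connected hypersurface, and let $N\subseteq\inte N'$ be two compact bicollars of $\Sigma$ in $L$. Since $L$ has no holonomy, Reeb stability provides an embedding $j:N'\times(-2\delta,2\delta)\to M$ with the following properties: $j(x,0)=x$, the curves $t\mapsto j(x,t)$ run forwards along the flow, and each slice lies in a leaf. Write $\Sigma_t=j(\Sigma\times\{t\})$ and $N_t=j(N\times\{t\})$.

Every point of a leaf has a neighbourhood in that leaf which meets at most one $N_t$ with $|t|\le\delta$. Therefore:
\begin{equation}\label{eq:fin}
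\text{a compact subset of a leaf meets only finitely many $N_t$ with $|t|\le\delta$.}
\end{equation}

\begin{theorem}\label{teo:pers} (Persistence) Suppose that $\Sigma$ is essential. If $|t|$ is small enough and $\Sigma_t\subseteq L$, then $\Sigma_t$ is essential too.
\end{theorem}

\begin{proof}
If some $\Sigma_t$ bounded a compact region, we would slide that region along the flow towards $\Sigma$. It cannot arrive, and we shall see that its intersection with a closed transversal prevents it from failing to arrive.
\smallskip

\fbox{Step 1} \emph{A closed transversal.} Take a sequence that diverges in one side of $\Sigma$ and converges in $M$. It meets infinitely many plaques of a small flow box, and only finitely many plaques of that box meet $\Sigma$. So the box contains an orbit segment, disjoint from $\Sigma$, whose endpoints and some interior point lie in that side. Join the endpoints by a path in the same side. The usual perturbation turns this loop into an immersed closed transversal $\gamma:\R/\mathbb{Z}\to M$ that meets $L$ and misses $\Sigma$.

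Shrink $\delta$ so that $\gamma$ misses every $\Sigma_t$ with $|t|\le\delta$. Using the holonomy of a path in $L$ from $\Sigma$ to $\gamma$, and shrinking $\delta$ again, we obtain an injective map $t\mapsto\theta(t)$ on $[-\delta,\delta]$ such that $\gamma(\theta(t))$ lies in the leaf of $\Sigma_t$.

Suppose now that $\Sigma_a$ bounds a compact region $B\subseteq L$, where $0<|a|\le\delta$. Reversing the flow if necessary, assume $a>0$. By van Kampen's theorem, the quotient of $\pi_1(B)$ by the normal closure of $\pi_1(\partial B)$ is a quotient of $\pi_1(L)$. Hence $\pi_1(B)$ is normally generated by $\pi_1(\partial B)$.
\smallskip

\fbox{Step 2} \emph{Sliding $B$.} Pull $\mathcal{F}$ back to $B\times\R$ by the map $(b,s)\mapsto\varphi_s(b)$. The result is transverse to the vertical lines. Call a function $B\to\R$ a \emph{section} if it is continuous and its graph is a leaf. Each $\Sigma_t$ corresponds to the graph of a function $\sigma_t:\partial B\to\R$, with $\sigma_a=0$ and $\sigma_t$ increasing in $t$. Let $J$ be the set of $t\in[0,a]$ for which $\sigma_t$ extends to a section $\tau_t$. For $t\in J$ put
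\[\iota_t(b)=\varphi_{\tau_t(b)}(b).\]
This maps $B$ into the leaf of $\Sigma_t$. It is a local homeomorphism at interior points, and it takes $\partial B$ homeomorphically onto $\Sigma_t$.

Clearly $a\in J$. The set $J$ is open in $[0,a]$: the graph of $\tau_t$ has trivial holonomy along loops in its boundary, hence along all loops, so Reeb stability applies. On the other hand $0\notin J$. Otherwise $\iota_0$ would show that $\Sigma$ is nullhomologous mod $2$ in $L$, whereas some properly embedded line crosses $\Sigma$ exactly once. So the component of $J$ containing $a$ is an interval $(c,a]$ with $c\ge0$ and $c\notin J$. On this interval $\tau_t$ is continuous and increasing in $t$.

Suppose that $\tau_c(b):=\lim_{t\downarrow c}\tau_t(b)$ were finite for every $b$. In a flow box around $(b,\tau_c(b))$, the graphs of the $\tau_t$ would then be plaques converging to the plaque through that point. Thus $\tau_c$ would be a section extending $\sigma_c$, which is impossible. Hence $\tau_t(b)\to-\infty$ for some $b\in B$.

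The points $\iota_t(b)$ therefore cover the whole negative semiorbit of $b$. This semiorbit accumulates somewhere in $M$, so it crosses some compact plaque $P$ at arbitrarily negative times. We get a strictly decreasing sequence $t_k\to c$ with $\iota_{t_k}(b)\in P$. The leaf $L'$ containing $P$ contains every $\Sigma_{t_k}$, and so it contains every $\gamma(\theta(t_k))$.
\smallskip

\fbox{Step 3} \emph{Counting intersections.} For $t\in(c,a]$ let
\[\nu(t)=\#\{(p,\theta)\in B\times\R/\mathbb{Z}:\ \iota_t(p)=\gamma(\theta)\}.\]
The curve $\gamma$ is transverse to the leaves and misses $\iota_t(\partial B)$. So each solution is isolated and continues uniquely when $t$ varies slightly, and by compactness no new solutions appear. Thus $\nu$ is finite and constant.

Given $m$, choose a compact connected set $Y\subseteq L'$ that contains $P$ and the points $\gamma(\theta(t_1)),\ldots,\gamma(\theta(t_m))$. By \eqref{eq:fin}, $Y$ misses $\Sigma_{t_k}$ for large $k$. Then $Y\cap\iota_{t_k}(B)$ is open and closed in $Y$, and it contains $\iota_{t_k}(b)$. Hence $Y\subseteq\iota_{t_k}(B)$, and $\nu(t_k)\ge m$. Since $m$ is arbitrary, this is a contradiction.
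\end{proof}

\section{The periodicity property}\label{sec:per}

\begin{theorem}\label{teo:per} (Periodicity) An isolated end of $L$ that is not recurrent is periodic.
\end{theorem}

\subsection{Three results on foliations} A leaf is \emph{proper} if it does not accumulate on itself, and \emph{semiproper} if it fails to do so from at least one side. A \emph{local minimal set} is a minimal set of the restriction of $\mathcal{F}$ to an open saturated set. It is either open, or a single proper leaf, or else it is called \emph{exceptional}.

Let $U\neq M$ be a connected open saturated set, and let $\hat U$ be its completion for the path metric induced by a Riemannian metric on $M$. Then $\hat U$ is a foliated manifold with boundary. The inclusion of $U$ extends to an immersion $\hat U\to M$ that takes each boundary component bijectively onto a semiproper leaf in the frontier of $U$. We identify the component with that leaf.

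\medskip
{\it Theorem.} (Dippolito \cite{Di}; see \cite[Section 5.2]{CaCo}) $\hat U$ is the union of a compact \emph{nucleus}, which may be taken arbitrarily large, and finitely many \emph{arms} $B\times[0,1]$. Here $B=B\times\{0\}$ is a closed, connected, noncompact submanifold of codimension zero of a boundary leaf, $\partial B$ is compact, $B\times\{1\}$ also lies in $\partial\hat U$, and the fibres $\{x\}\times[0,1]$ are orbit segments.

\medskip
{\it Theorem.} (Cantwell and Conlon \cite{CC81}; see \cite[Section 8.3]{CaCo}) Every semiproper leaf of a $C^2$ foliation lies in a local minimal set. Equivalently, a leaf at infinite level has no proper side.

\medskip
{\it Theorem.} (Duminy; see \cite{CC02}) If $F$ is a semiproper leaf in an exceptional local minimal set $X$ of a $C^2$ foliation, then the ends of $F$ whose limit sets contain $X$ form a Cantor set.
\medskip

We use the last two only through the following consequence.

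\begin{lemma}\label{lem:dum}
No isolated end of a semiproper leaf $F$ is recurrent.
\end{lemma}

\begin{proof}
A proper leaf has no recurrent ends, and the leaves of an open local minimal set are not semiproper. So we may assume that $F$ lies in an exceptional local minimal set $X$. The limit set of a recurrent end contains $\overline{F}\supseteq X$. Such an end belongs to Duminy's Cantor set, so it is not isolated.
\end{proof}

\subsection{The end does not enter the arms} Let $e$ be an isolated end of $L$ that is not recurrent, and let $E$ be a nice neighbourhood of $e$. The saturated set $Z=\lim(e)$ is disjoint from $L$. Let $U$ be the component of $M-Z$ that contains $L$. A sequence that diverges in $E$ can accumulate only on $Z$, so the inclusion $E\to U$ is a proper map. In particular, $E$ meets each open orbit segment in $U-\partial E$ in a closed discrete set. Choose the nucleus of $\hat U$ so large that the arms miss $\partial E$.

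\begin{lemma}\label{lem:arms}
$E$ does not meet any arm.
\end{lemma}

\begin{proof}
Suppose that $E$ meets an arm $V=B\times[0,1]$, where $B$ lies in the boundary leaf $F\subseteq Z$. We may assume that the fibres run forwards along the flow. Since $V$ misses $\partial E$, the set $E\cap V$ is a union of leaves of $V$. Each of these covers $B$, so $E$ meets every fibre. We shall see that, far enough out, $E$ contains a one-sheeted copy of an end of $F$.

Fix a finite regular cover of $M$ by flow boxes, each relatively compact in a larger one. Because $\mathcal{F}$ is $C^2$, there are $\eta,\lambda>0$ with the following property. Whenever two plaques $P$ and $P'$ meet, the change of transverse coordinate $h_{PP'}$ between the larger boxes is defined within distance $\eta$ of the coordinate of $P$, and satisfies $|h_{PP'}''/h_{PP'}'|\le\lambda$ there.

For a plaque $P\subseteq B$, let $I_P$ be the interval of transverse coordinates in the larger box that starts at $P$ and runs forwards until it first meets $Z$ again or leaves the box. Intervals that belong to the same box have disjoint interiors. Therefore
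\[\sum_{P\subseteq B}|I_P|<\infty.\]
After discarding finitely many plaques we may assume that every $I_P$ is shorter than $\eta$ and has both endpoints in $Z$. Then $I_P$ parametrizes the fibres of $V$ over $P$, and $h_{PP'}(I_P)=I_{P'}$. The set $E$ determines a nonempty discrete set $Y_P\subseteq\inte I_P$, and $h_{PP'}(Y_P)=Y_{P'}$.

Let $\Gamma$ be the locally finite graph whose vertices are the remaining plaques, with an edge between any two that meet. If $h$ is the composition of the coordinate changes along a path $P_0,\ldots,P_m$ in $\Gamma$, the chain rule gives
\begin{equation}\label{eq:dist}
\left|\log\frac{h'(s)}{h'(s')}\right|\le\lambda\sum_{i=0}^{m-1}|I_{P_i}|\qquad\text{for all } s,s'\in I_{P_0}.
\end{equation}

Since $B$ is connected and noncompact, $\Gamma$ contains an infinite path $P_0,P_1,\ldots$ without repeated vertices. Pick $y_0\in Y_{P_0}$ and transport it along this path to points $y_k\in Y_{P_k}$. Some interval around $y_0$ contains no other point of $Y_{P_0}$. The bound \eqref{eq:dist} is uniform along the path, so there is $\kappa>0$ such that
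\begin{equation}\label{eq:sep}
|y-y_k|\ge\kappa|I_{P_k}|\qquad\text{for all $k$ and all } y\in Y_{P_k}-\{y_k\}.
\end{equation}

Choose $\epsilon>0$ with $\exp(\epsilon)-1<\kappa$. Remove finitely many vertices from $\Gamma$ so that the remaining ones satisfy $2\lambda\sum|I_P|<\epsilon$. Let $\Gamma'$ be the component of what is left that contains a tail $P_k,P_{k+1},\ldots$ of our path. A spanning tree shows that the loops of $\Gamma'$ based at $P_k$ are generated by loops that leave each vertex at most twice. Such a loop induces a diffeomorphism $h$ of $I_{P_k}$. It fixes the endpoints, so its derivative equals $1$ somewhere. By \eqref{eq:dist} we have $|h'-1|<\kappa$, and hence $|h(y_k)-y_k|<\kappa|I_{P_k}|$. Now \eqref{eq:sep} forces $h(y_k)=y_k$.

Thus every loop in $\Gamma'$ fixes $y_k$. It follows that $E$ contains the graph of a continuous function, with values in $(0,1)$, defined on the union $B'$ of the plaques of $\Gamma'$. The frontier of $B'$ in $F$ is compact, because it is covered by the finitely many plaques that were removed or that meet $\partial B$. Also, $B'$ is not relatively compact. So it contains a closed, connected, noncompact submanifold $B''$ of codimension zero with compact boundary.

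The graph over $B''$ is a closed noncompact subset of $E$ with compact frontier. It is therefore a neighbourhood of $e$, and has just one end. Hence $B''$ has just one end $e''$, which is an isolated end of $F$. The lengths of the fibres of $V$ tend to zero at infinity, so
\[\lim(e'')=\lim(e)=Z\supseteq F.\]
Thus $e''$ is recurrent, and this contradicts Lemma \ref{lem:dum}.
\end{proof}

\subsection{The proof of Theorem \ref{teo:per}} By Lemma \ref{lem:arms}, $E$ lies in the nucleus. So the limit set of $e$ in $\hat U$ is nonempty, compact and saturated, and it is contained in $\partial\hat U$. Let $F$ be a boundary leaf in it. Being closed in $\hat U$, the leaf $F$ is compact.

Choose a collar $F\times[0,1]\subseteq\hat U$ that misses $\partial E$ and whose fibres are orbit segments. Then $E\cap(F\times(0,1])$ is closed in $F\times(0,1]$ and transverse to the fibres. Since $E$ accumulates on every point of $F$, it meets each fibre in a sequence that decreases to $0$.

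For $0<s\le1$, the set $E\cap(F\times(0,s])$ is closed in $E$, is noncompact, and has compact frontier. These sets are therefore neighbourhoods of $e$. They have empty intersection, so they form a basis. Let
\[O=\{e\}\cup\bigl(E\cap(F\times(0,1))\bigr).\]
Define $g:O\to O$ by fixing $e$ and sending every other point to the next point of $E$ below it in its fibre. This map is injective. It is continuous at $e$ by the description of the basis. It is continuous elsewhere because, locally, $E$ is a locally finite union of disjoint graphs over $F$.

For each $s>0$, compactness bounds the number of points of $E$ in $\{x\}\times[s,1]$ independently of $x$. Hence $g^k(O-\{e\})\subseteq F\times(0,s)$ for large $k$, and $\{e\}$ is an attractor. \qed

\section{The finiteness property}\label{sec:fin}

\begin{theorem}\label{teo:fin} (Finiteness) Let $L$ be a simply connected leaf with at least two ends, and let $e$ be an isolated end of $L$. Then $\rho(e)<\infty$. If $\dim L=3$, then $e$ is periodic.
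\end{theorem}

\begin{proof}
If $e$ is not recurrent, apply Theorem \ref{teo:per} and Lemma \ref{lem:per}.

Suppose that $e$ is recurrent. Choose a smooth essential hypersurface $\Sigma\subseteq L$, and use the notation of Section \ref{sec:pers}. Let $E$ be any nice neighbourhood of $e$ disjoint from $N$. The closure of $E$ in $M$ contains $\Sigma$, so $E$ meets $N_t$ for infinitely many values of $t$ that accumulate at $0$. By \eqref{eq:fin}, only finitely many of these slices meet $\partial E$. Hence $\Sigma_t\subseteq\inte E$ for some arbitrarily small $t$, and by Theorem \ref{teo:pers} we may take this $\Sigma_t$ to be essential.

The set $L-\inte E$ is connected, so it lies in one side of $\Sigma_t$. The other side is noncompact and contained in $E$, so it is a nice neighbourhood of $e$. Thus $e$ has arbitrarily small nice neighbourhoods bounded by copies of $\Sigma$, and $\rho(e)<\infty$.

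Now let $\dim L=3$. Since $L$ contains an essential surface, $\pi_2(L)=H_2(L)\ne0$. The sphere theorem gives an embedded sphere that is not nullhomologous, and we may use it as $\Sigma$. Then $e$ has a nested basis of neighbourhoods bounded by disjoint spheres. The compact region between two consecutive spheres is simply connected by van Kampen's theorem, so it is $\Sp^2\times[0,1]$ by the Poincar\'e conjecture. Hence $e$ has a neighbourhood $\Sp^2\times[0,\infty)$, and a translation shows that it is periodic.
\end{proof}

This completes the proof of Theorem \ref{teo:arc}.

\section{The $3$--manifolds that can be leaves}\label{sec:char}

Let $L$ be a simply connected $3$--manifold with $k$ ends, where $1\le k<\infty$. By Poincar\'e duality $H_2(L)=\mathbb{Z}^{k-1}$. If $k=1$, then $L$ is contractible. If $k\geq 2$, we can cut along an essential sphere and cap off with balls. By induction,
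\[L=W_1\#\cdots\#W_k,\]
where the $W_i$ are contractible open $3$--manifolds whose ends are those of $L$. Say that $W_i$ \emph{is a basin} if some homeomorphism of $W_i$ has an attractor whose basin is all of $W_i$.

\begin{theorem}\label{teo:char}
For $2\le k<\infty$ the following are equivalent:
\begin{enumerate}
\item[({\it i}\/)] $L$ is a leaf,
\item[({\it ii}\/)] every end of $L$ is periodic,
\item[({\it iii}\/)] every $W_i$ is a basin,
\item[({\it iv}\/)] $L$ is homeomorphic to a proper leaf of a $C^\infty$ foliation.
\end{enumerate}
\end{theorem}

The main point left is to extend the dynamics near an end to the whole of $W_i$. Recall that, by the Poincar\'e conjecture, a contractible open $3$--manifold is irreducible. By a theorem of McMillan \cite{Mc1}, it is then exhausted by handlebodies.

\begin{lemma}\label{lem:ext}
Let $W$ be a contractible open $3$--manifold whose end is periodic. Then there are a diffeomorphism $f:W\to W$ and a nice neighbourhood $E$ of the end such that $f(E)\subseteq\inte E$ and $\bigcap_m f^m(E)=\emptyset$.
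\end{lemma}

\begin{proof}
Take $g$ and $E$ as in Lemma \ref{lem:per}. Replacing $g$ with a power, assume $g(E)\subseteq\inte E$. Let $K=W-\inte E$ and $X=E-\inte g(E)$. Then $W$ is obtained from $K$ by attaching an infinite chain of copies of $X$, all glued to each other by the same map, and $g$ shifts the chain. Compact $3$--manifolds can be smoothed, and homeomorphisms of surfaces are isotopic to diffeomorphisms. So we may assume that $g$ is a smooth embedding of $E$.

Put $K'=W-\inte g(E)$. For a handlebody $H$ that contains $K$ in its interior, let $H'=K'\cup g(H\cap E)$. Choose $H$ so large that the maps $\pi_1(K)\to\pi_1(H)$ and $\pi_1(K')\to\pi_1(H')$ are both trivial. By van Kampen's theorem,
\[\pi_1(H)=\pi_1(H\cap E)\big/\langle\!\langle\pi_1(\partial E)\rangle\!\rangle,\qquad
\pi_1(H')=\pi_1(g(H\cap E))\big/\langle\!\langle\pi_1(g(\partial E))\rangle\!\rangle.\]
So $g$ carries the curves of $\partial H$ that are nullhomotopic in $H$ to curves of $\partial H'$ that are nullhomotopic in $H'$.

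Apply this to the boundaries of a complete system of meridian disks of $H$. By Dehn's lemma, their images bound disjoint disks in $H'$. Cutting $H'$ along these disks leaves a compact submanifold of $W$ bounded by a sphere, and this is a ball. Hence $g|_{\partial H}$ extends to a diffeomorphism $H\to H'$. We obtain a diffeomorphism $f$ of $W$ that agrees with $g$ outside a compact set. Finally, replace $E$ with $g^m(E)$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:char}]
({\it iv}\/) $\Rightarrow$ ({\it i}\/) is trivial, and ({\it i}\/) $\Rightarrow$ ({\it ii}\/) is Theorem \ref{teo:fin}.
\smallskip

({\it ii}\/) $\Rightarrow$ ({\it iii}\/) In the notation of Lemma \ref{lem:ext}, $f^{-1}$ sends the compact set $W_i-\inte E$ into its own interior, and every compact set eventually enters it. The intersection of its iterates under $f^{-1}$ is an attractor with basin $W_i$.
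\smallskip

({\it iii}\/) $\Rightarrow$ ({\it ii}\/) Let $K$ be an attractor for $h$ with basin $W_i$, and let $e$ be the end of $W_i$. If $C\subseteq(W_i-K)\cup\{e\}$ and $D\subseteq W_i$ are compact, then $h^m(D)$ misses $C$ for large $m$. So $h^{-m}(C)$ misses $D$, and $\{e\}$ is an attractor for $h^{-1}$ on $(W_i-K)\cup\{e\}$.
\smallskip

({\it ii}\/) $\Rightarrow$ ({\it iv}\/) We suspend a diffeomorphism of $L$ and add compact leaves at infinity. Let $f_i:W_i\to W_i$ be given by Lemma \ref{lem:ext}. After squaring, $f_i$ preserves orientation. After composing with a compactly supported diffeomorphism, it is the identity near the balls used to form the connected sum. The $f_i$ then combine into a diffeomorphism $f$ of $L$. There is a disjoint union $E$ of nice neighbourhoods of the $k$ ends such that $f(E)\subseteq\inte E$ and $\bigcap_m f^m(E)=\emptyset$.

The map $f$ generates a free, properly discontinuous action on the open set $O=\bigcup_m f^{-m}(E)$, with compact fundamental domain $E-\inte f(E)$. The quotient $F$ is a closed $3$--manifold. Choose a smooth function $u:O\to\R$ with $u\circ f=u+1$. Then $du$ descends to a closed $1$--form $\omega$ on $F$. Each set $\{u\ge c\}$ is closed in $L$ and has relatively compact complement.

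Let $T$ be the quotient of $L\times\R$ by $(x,s+1)\sim(f(x),s)$, foliated by the copies of $L$. The function $v=u+s$ is well defined on the image of $O\times\R$. Together with the projection to $F$, it identifies this image with $F\times\R$. The set $\{v\ge0\}$ is closed in $T$ and has relatively compact complement.

Put $y=\exp(-v)$ and attach $F\times\{y=0\}$ to $T$. This gives a compact $4$--manifold with boundary $F$. Near the boundary, $ds=-dy/y-\omega$, so the foliation is defined by the nonsingular form $dy+y\,\omega$. This form extends smoothly across $y=0$, and its kernel is invariant under $y\mapsto-y$. The double is therefore a closed manifold with a $C^\infty$ foliation, in which $L$ is a proper leaf.
\end{proof}

\begin{example}
The Whitehead manifold is the union of the iterates $h^m(V)$ of a solid torus $V$ under a homeomorphism $h$ with $V\subseteq\inte h(V)$. It is therefore a basin, and so is $\R^3$. Hence the Whitehead manifold minus a point is a leaf. It has the same homotopy type as $\R^3-A^*$ and it too has a wild end, so neither feature accounts for Theorem \ref{teo:arc}.
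\end{example}

\begin{corollary}
For each $k$ with $2\le k<\infty$, only countably many simply connected $3$--manifolds with $k$ ends are leaves, and uncountably many are not.
\end{corollary}

\begin{proof}
As in the proof of Lemma \ref{lem:ext}, a $3$--manifold whose finitely many ends are periodic is determined by finitely many compact $3$--manifolds and isotopy classes of gluing maps. There are countably many such data.

McMillan \cite{Mc2} constructed uncountably many pairwise nonhomeomorphic contractible open $3$--manifolds. Remove $k-1$ points from each of those different from $\R^3$. The results are still pairwise nonhomeomorphic, because the punctures are exactly the ends with a neighbourhood $\Sp^2\times[0,\infty)$.
\end{proof}

\section{Higher dimensions}\label{sec:high}

In higher dimensions, Grushko's theorem takes the place of the inequality $r(A^*)\ge\sum r(F_i)$.

\begin{theorem}\label{teo:high}
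For every $n\ge4$ there is an open $n$--manifold with the homotopy type of $\Sp^{n-1}$ that is not a leaf.
\end{theorem}

\begin{proof}
Let $C$ be a compact contractible smooth $n$--manifold whose boundary is not simply connected \cite{Ma,Ne}. Put $K_1=C$. Obtain $K_{m+1}$ from $K_m$ by adding an outer collar and then attaching a copy of $C$ along a boundary disk. The union $W$ of the $K_m$ is a contractible open manifold. Denote its end by $e$.

The boundary $\partial K_m$ is a connected sum of $m$ copies of $\partial C$. By Grushko's theorem, its fundamental group needs at least $m$ generators. Each copy of $C$ retracts onto its attaching disk, so $W-\inte K_m$ retracts onto $\partial K_m$.

If $E\subseteq W-K_m$ is a nice neighbourhood of $e$, then $\partial E$ is homologous to $\partial K_m$ in $W-\inte K_m$. The retraction thus restricts to a map $\partial E\to\partial K_m$ of degree $\pm1$, and such a map is surjective on fundamental groups. Hence $\rho(e)\ge m$ for every $m$. The complement of a point in $W$ has two ends and the homotopy type of $\Sp^{n-1}$. By Theorem \ref{teo:fin} it is not a leaf.
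\end{proof}

\section{Final remarks and open questions}\label{sec:final}

\subsection{} The end of a proper contractible leaf is not recurrent. So Theorem \ref{teo:per} and the constructions of Section \ref{sec:char} show that a contractible open $3$--manifold is homeomorphic to a \emph{proper} leaf if and only if it is a basin. In particular, $\Sp^3-A^*$ is not a proper leaf. We cannot exclude nonproper leaves here, because a manifold with one end has no essential hypersurface to which Theorem \ref{teo:pers} could be applied.

\smallskip
{\bf Question 1.} Is there a contractible $3$--manifold that is not a leaf? Is $\Sp^3-A^*$ an example?

\subsection{} The $C^2$ hypothesis was needed for the estimate \eqref{eq:dist} and for Lemma \ref{lem:dum}. The examples of \cite{Gh,INTT} do not require it.

\smallskip
{\bf Question 2.} Is $\R^3-A^*$ homeomorphic to a leaf of a codimension one foliation of class $C^1$, or $C^0$, of a closed manifold?

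\subsection{} Theorem \ref{teo:fin} allows infinitely many ends, but it only constrains the isolated ones.

\smallskip
{\bf Question 3.} Which simply connected $3$--manifolds with a Cantor set of ends are leaves?

\end{document}
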